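\documentclass[a4paper]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\proofstep}[1]{\medbreak{\noindent\itshape #1.}}

\title{Optimal uniform-in-time propagation of chaos\\
for kinetic mean field Langevin dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the rate of uniform-in-time propagation of chaos for the kinetic mean
field Langevin dynamics with a functionally convex energy. We work under the
assumptions of Chen, Lin, Ren and Wang, which put no restriction on the strength
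of the interaction. For i.i.d.\ initial values of finite second moment, the
relative entropy of the $N$-particle law with respect to the tensorized mean
field law is bounded uniformly in time and in $N$. For sub-Gaussian initial
values, that of the $k$-particle marginal is $O(k^2/N^2)$, uniformly in time.
Both rates are optimal, and the second can fail when the initial law has no third
moment. The proof passes from a global R\'enyi bound to the local rate by a mutual
information inequality and does not use the BBGKY hierarchy.
\end{abstract}

\noindent\textit{MSC2020 Subject Classifications:} 60J60, 60K35 (primary);
35B40, 35Q83, 35Q84 (secondary)

\tableofcontents

\section{Introduction}

The kinetic \emph{mean field Langevin} (MFL) dynamics models the training of a
wide two-layer neural network by noisy gradient descent with momentum. A network
of $N$ neurons is its $N$-particle approximation. Since training runs for a long
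time, the approximation error should not grow with time. Such a uniform-in-time
\emph{propagation of chaos} (POC) was established by Chen, Lin, Ren and Wang
\cite{CLRW} for energies that are convex in the functional sense. Their proof
joins a short-time bound, which grows exponentially, to a long-time bound, which
carries a factor $N$. A power of $N$ is lost where the two meet. In this paper we
remove that loss and then obtain the optimal rate for the marginals.

\subsection{Settings and main results}

Given $F:\cP_2(\R^d)\to\R$, put $b(m,x)=-D_mF(m,x)$. We compare the mean field
dynamics
\begin{equation}\label{eq:mf}
dX_t=V_t\,dt,\qquad
dV_t=\bigl(-V_t+b(\Law(X_t),X_t)\bigr)dt+\sqrt2\,dW_t
\end{equation}
with the particle system, driven by independent Brownian motions,
\begin{equation}\label{eq:ps}
dX^i_t=V^i_t\,dt,\qquad
dV^i_t=\bigl(-V^i_t+b(\mu_t,X^i_t)\bigr)dt+\sqrt2\,dW^i_t,\qquad
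\mu_t=\frac1N\sum_{j=1}^N\delta_{X^j_t}.
\end{equation}
Let $m_t$ be the law of $Z_t=(X_t,V_t)$, let $m^N_t$ be that of
$\mathbf Z_t=(Z^1_t,\dots,Z^N_t)$, and let $m^{N,k}_t$ be that of the first $k$
particles.

For $m^N_0=m_0^{\otimes N}$, optimizing \cite[Theorem 2.3]{CLRW} gives
$\sup_{t\ge1}H(m^N_t|m_t^{\otimes N})=O(N^{1-\theta})$, and hence
$O(kN^{-\theta})$ for $k$ particles. The exponent $\theta\in(0,1)$ is small when
the interaction is strong. With the same assumptions on $F$, we show that
\begin{itemize}
\item $\sup_{t\ge0}H(m^N_t|m_t^{\otimes N})=O(1)$ for every $m_0\in\cP_2$, and
hence $O(k/N)$ for $k$ particles;
\item $\sup_{t\ge0}H(m^{N,k}_t|m_t^{\otimes k})=O(k^2/N^2)$ for every
sub-Gaussian $m_0$;
\item in neither class of initial laws can the power of $N$ be improved.
\end{itemize}

\subsection{Related works}

\paragraph{Convex energies.}
The overdamped MFL dynamics was introduced in \cite{HRSS}, and its uniform-in-time
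POC was proved in \cite{CRW}; see \cite{SNW} for weak errors under a
superquadratic confinement. Logarithmic Sobolev inequalities that are uniform in
$N$ were obtained later in \cite{WangS,CNZ}. They improve the long-time bound, but
joining it to a short-time bound still costs a power of $N$.

\paragraph{Sharp local rates.}
The rate $k^2/N^2$ was discovered by Lacker \cite{Lacker} through the BBGKY
hierarchy. It was made uniform in time for weak pair interactions in
\cite{LLF,MRW}. Ren and Wang \cite{RW} removed the smallness condition for Gibbs
measures with pair interactions, and Zhang \cite{Zhang} obtained stationary
R\'enyi bounds for weak pair interactions.

The closest result to ours is that of Arnese and Lacker \cite{AL}, who allow a
non-linear dependence on the measure. Their uniform-in-time theorem assumes a
sub-Gaussian initial law, non-degenerate noise, six bounded derivatives,
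displacement monotonicity and a small interaction. They leave open both the
removal of the smallness condition and the functionally convex regime. We treat
that regime for the kinetic dynamics, with no smallness condition. We do not
consider the overdamped dynamics.

\paragraph{Stability and modulated energies.}
Delarue and Tse \cite{DT} derived uniform-in-time weak errors of order $1/N$ on
the torus from the stability of the linearized flow, and we use this principle for
the one-particle marginal. Bernou and Duerinckx \cite{BD} studied weakly
interacting kinetic systems along related lines. Our global estimate builds on the
exponential moment method of Jabin and Wang \cite{JW} and on the modulated free
energy of Bresch, Jabin and Wang \cite{BJW}; see \cite{FW} for a recent kinetic
version. The idea that relaxation of the limit makes the Gr\"onwall coefficient
integrable in time is taken from Chodron de Courcel, Rosenzweig and Serfaty
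\cite{CRS}.

\subsection{Main contributions}

\paragraph{A global R\'enyi bound.}
We use a pathwise form of the modulated free energy, in the spirit of Jarzynski's
identity \cite{Jar}. It controls all moments of the log-density of the particle
system. To close it we extend the Jabin--Wang estimate to non-linear functionals
with a bounded second derivative, and to weights that are only square integrable.

\paragraph{From global to local.}
Smallness enters the hierarchy method when the conditional law of one particle,
given $k$ others, is compared with $m_t$. We estimate this law by a static
argument (Lemma~\ref{lem:static}). The $k$ particles carry information $O(k/N)$
about half of the system. An empirical average over that half is sub-Gaussian at
scale $N^{-1/2}$, so the conditioning moves it by $O(\sqrt k/N)$.

\paragraph{Estimates on the mean field flow.}
We prove a pointwise decay of the velocity score and a hypercontractivity property
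along the flow. Kinetic hypercontractivity is known for dissipative drifts
\cite{WangFY} and for convex potentials \cite{LiLu}. As in \cite{LiLu} we pass
through controlled processes, but we need no spatial convexity.

\subsection{Notations}

We write $z=(x,v)$ and $w(z)=1+|z|$. As an argument of $F$ or $b$, a measure on a
larger space stands for its $x$-marginal. For a signed measure $\eta$ we put
$\langle\eta,\varphi\rangle=\int\varphi\,d\eta$, $\|\eta\|=\int|d\eta|$ and
$\|\eta\|_w=\int w\,|d\eta|$. The relative entropy $H$ dominates
$\int(\sqrt\nu-\sqrt{\nu'})^2$, so Cauchy--Schwarz gives
\begin{equation}\label{eq:pinsker}
\|\nu-\nu'\|_w^2\le2\langle\nu+\nu',w^2\rangle\,H(\nu|\nu').
\end{equation}
The \emph{Gibbs formula} is
$\log\langle\nu,e^\varphi\rangle=\sup_\lambda\{\langle\lambda,\varphi\rangle-H(\lambda|\nu)\}$.
We use the elementary properties of the Orlicz norms $\psi_1$ and $\psi_2$
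\cite[Chapter 2]{Ver}. In particular $\|Y\|_{\psi_1}$ is comparable to
$\sup_{q\ge1}\|Y\|_q/q$. A law $m_0$ is \emph{sub-Gaussian} if
$\int e^{\varepsilon|z|^2}dm_0<\infty$ for some $\varepsilon>0$.

Let $(Z^1,\dots,Z^N)$ be exchangeable, let $H_k$ be the entropy of its
$k$-marginal relative to $m^{\otimes k}$, and suppose $H_N<\infty$. Put
$\nu^k=\Law(Z^N|Z^1,\dots,Z^k)$ for $0\le k<N$. Then $(\nu^k)$ is a martingale and
the chain rule gives
\begin{equation}\label{eq:chain}
d_k:=H_{k+1}-H_k=\E H(\nu^k|m),\qquad d_k-d_{k-1}=\E H(\nu^k|\nu^{k-1})\ge0.
\end{equation}
Thus $k\mapsto H_k$ is convex and $H_k\le kH_N/N$.

The positive constants $C$ and $c$ may change between occurrences. They may depend
on $d$, $F$ and $m_0$, but never on $N$, $k$, $t$ or $m^N_0$.

\paragraph{Organization of paper.}
Section~\ref{sec:main} states the results and Section~\ref{sec:ex} shows that they
are optimal. Section~\ref{sec:flow} concerns the mean field flow. The global and
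local estimates are proved in Sections~\ref{sec:global} and~\ref{sec:local}. The
appendices contain the concentration estimates and two facts on linear equations.

\section{Assumptions and main results}\label{sec:main}

\paragraph{Assumptions.}
Throughout the paper $F$ satisfies the hypotheses of \cite[Theorem 2.3]{CLRW},
which we write with a single constant $M>0$.
\begin{itemize}
\item[(A1)] $F$ is convex along the segments $(1-s)m+sm'$.
\item[(A2)] $|D_mF(m,x)-D_mF(m',x')|\le M\bigl(W_1(m,m')+|x-x'|\bigr)$.
\item[(A3)] The probabilities proportional to
$\exp\bigl(-\frac{\delta F}{\delta m}(m,x)\bigr)dx$ satisfy a logarithmic Sobolev
inequality (LSI) with a constant independent of $m$.
\item[(A4)] $F$ is three times differentiable in measure,
$|D_m^2F|_{\mathrm{op}}\le M$, and every kernel
$\Gamma(y,y')=\nabla_x\frac{\delta^3F}{\delta m^3}(m',x,y,y')$ satisfies, for all
$m\in\cP_2(\R^d)$,
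\[
\Bigl|\iint\bigl(\Gamma(y,y)-\Gamma(y,y')\bigr)m(dy)m(dy')\Bigr|\le M.
\]
\end{itemize}
As usual, differentiability includes the joint continuity of these derivatives, so
that their order may be exchanged.

\paragraph{Taylor estimates.}
Let $K_m(x,x')=\frac{\delta b}{\delta m}(m,x,x')$, normalized by $K_m(x,0)=0$. For
$\eta$ of zero mass, set
\[
K_m\eta(x)=\int K_m(x,x')\,\eta(dx'),\qquad
r_m(\nu,x)=b(\nu,x)-b(m,x)-K_m(\nu-m)(x).
\]
The kernel is $M$-Lipschitz in $x'$, so $|K_m\eta|\le M\|\eta\|_w$.

Taking $m=(\delta_y+\delta_{y'})/2$ in (A4) bounds
$\Gamma(y,y)+\Gamma(y',y')-\Gamma(y,y')-\Gamma(y',y)$ by $4M$. Hence the symmetric
form $\iint\Gamma\,d\eta\,d\eta'$ on measures of zero mass is bounded by
$2M\|\eta\|\|\eta'\|$. It follows that
\begin{equation}\label{eq:taylor}
|r_m(\nu,x)|\le M\|\nu-m\|^2,\qquad
|(K_\nu-K_m)\eta(x)|\le2M\|\nu-m\|\,\|\eta\|.
\end{equation}
We abbreviate $b_t=b(m_t,\cdot)$, $K_t=K_{m_t}$ and $r_t=r_{m_t}$.

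\paragraph{Main results.}
The first theorem has exactly the hypotheses of \cite[Theorem 2.3]{CLRW}.

\begin{thm}[Global propagation of chaos]\label{thm:global}
Assume (A1)--(A4) and let $m_0\in\cP_2(\R^{2d})$. There exists $C$ such that for
all $N\ge2$, $m^N_0\in\cP_2(\R^{2dN})$ and $t>0$,
\[
H\bigl(m^N_t\big|m_t^{\otimes N}\bigr)\le
C\Bigl(1+\frac{W_2^2(m^N_0,m_0^{\otimes N})}{(t\wedge1)^3}\Bigr).
\]
In particular, if $m^N_0=m_0^{\otimes N}$, then
$\sup_{t\ge0}H(m^{N,k}_t|m_t^{\otimes k})\le Ck/N$ for $1\le k\le N$.
\end{thm}

We prove it in Section~\ref{sec:global}. The second theorem, proved in
Section~\ref{sec:local}, gives the sharp local rate and the Wasserstein bounds.

\begin{thm}[Sharp local propagation of chaos]\label{thm:local}
Assume (A1)--(A4) and let $m_0$ be sub-Gaussian. There exist $C$ and $T$ such that
the following holds for all $N\ge2$ and $1\le k\le N$.
\begin{itemize}
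\item[(i)] If $m^N_0=m_0^{\otimes N}$, then
\[
\sup_{t\ge0}H\bigl(m^{N,k}_t\big|m_t^{\otimes k}\bigr)\le C\frac{k^2}{N^2},\qquad
\sup_{t\ge T}W_2^2\bigl(m^{N,k}_t,m_t^{\otimes k}\bigr)\le C\frac{k^2}{N^2}.
\]
If $m_0$ satisfies an LSI, the second bound holds with $T=0$.
\item[(ii)] For every $m^N_0\in\cP_2(\R^{2dN})$,
\[
\sup_{t\ge0}W_2^2\bigl(m^N_t,m_t^{\otimes N}\bigr)
\le C\bigl(1+W_2^2(m^N_0,m_0^{\otimes N})\bigr).
\]
\end{itemize}
\end{thm}

One might hope for the rate $k^2/N^2$ for every $m_0\in\cP_2$. This is false.

\begin{prop}[Optimality]\label{prop:opt}
Let $d=1$, $F(m)=\frac12\int x^2\,dm+\frac12(\int x\,dm)^2$ and
$m^N_0=m_0^{\otimes N}$. Then (A1)--(A4) hold, and:
\begin{itemize}
\item[(i)] for every $m_0\in\cP_2$, we have
$\liminf_{t\to\infty}H(m^{N,k}_t|m_t^{\otimes k})\ge k^2/(16N^2)$;
\item[(ii)] for every $\alpha\in(2,3)$ there are a time $t_*$ and a law $m_0$ with
finite moments of all orders below $\alpha$ such that, for large $N$ and all
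$k\le N$,
\[
H\bigl(m^{N,k}_{t_*}\big|m_{t_*}^{\otimes k}\bigr)\ge
c\,\frac kN\Bigl(\frac{\sqrt k}N\Bigr)^{\alpha-2}(\log N)^{-\alpha/2}.
\]
\end{itemize}
\end{prop}

\paragraph{Comments on the assumptions.}
Letting $\alpha\downarrow2$ shows that the rate $k/N$ in Theorem~\ref{thm:global}
cannot be improved by any power of $N$ on $\cP_2$. Taking $k=1$ shows that no
moment condition of order below three can replace the tail condition in
Theorem~\ref{thm:local}. That condition is equivalent to the $T_1$ inequality
assumed in \cite{AL}.

We do not settle the local rate for initial laws that have a third moment but are
not sub-Gaussian. Our Wasserstein bounds are restricted to sub-Gaussian $m_0$, and
we do not track the dependence of the constants on $d$.

\section{Examples and optimality}\label{sec:ex}

The regularized quadratic loss of a two-layer network satisfies (A1)--(A4) under
the conditions of \cite[Section 3]{CLRW}. With the usual Gaussian initialization,
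Theorem~\ref{thm:local} therefore bounds both the entropy and the squared
Wasserstein error of $k$ neurons by $Ck^2/N^2$ throughout the training.

The lower bounds come from a linear model. Part (i) is the usual Gaussian
computation, as in \cite{Lacker}.

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
Here $b(m,x)=-x-\int x'\,m(dx')$, the measures in (A3) are Gaussians of variance
one, and the third derivative vanishes. So the assumptions hold.

\proofstep{Equilibrium}
As $t\to\infty$, $m_t$ tends to the standard Gaussian. The law $m^N_t$ tends to the
centered Gaussian with independent standard velocities and spatial covariance
$I-\mathbf1\mathbf1^{\mathsf T}/(2N)$. The relative entropy of the limiting
$k$-marginals is $\frac12(-s-\log(1-s))\ge s^2/4$, where $s=k/(2N)$. Lower
semicontinuity gives (i).

\proofstep{Heavy tails}
Let $V_0=0$ and let $X_0$ be symmetric with $\PP(|X_0|>s)=s^{-\alpha}$ for
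$s\ge1$. For $j=1,2$, let $A_j$ solve $\ddot A+\dot A+jA=0$ with $A(0)=1$ and
$\dot A(0)=0$. Writing $\bar X_0=N^{-1}\sum_iX^i_0$, we have
\[
X_t=A_1(t)X_0+G_t,\qquad X^i_t=A_1(t)(X^i_0-\bar X_0)+A_2(t)\bar X_0+G^i_t,
\]
where $G_t$ and $(G^i_t)_i$ are centered Gaussians independent of the initial
values. The zeros of $A_1$ and $A_2$ form arithmetic progressions whose steps have
ratio $\sqrt{7/3}$. So we can choose $t_*>0$ with $A_1(t_*)=0\ne A_2(t_*)$.

Put $S=k^{-1/2}\sum_{i\le k}x^i$. Under $m_{t_*}^{\otimes k}$ it is a centered
Gaussian of variance $\sigma^2>0$, independent of $k$. The event
$\{|S|>2\sigma\sqrt{\log N}\}$ thus has probability $q\le2N^{-2}$.

Under $m^{N,k}_{t_*}$, the variable $S$ is $\sqrt kA_2(t_*)\bar X_0$ plus an
independent centered Gaussian. L\'evy's inequality for the largest of independent
symmetric summands shows that the same event has probability
\[
p\ge cN\Bigl(\frac{\sqrt k}{N\sqrt{\log N}}\Bigr)^\alpha.
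\]
Since $\alpha<3$, we have $p\ge e^2q$ for large $N$. The relative entropy is then
at least $p\log(p/q)-p\ge p$.
\end{proof}

\section{Long-time behavior of the mean field flow}\label{sec:flow}

\subsection{Collection of known results}

The dynamics \eqref{eq:mf} has a unique invariant measure of the form
$\pi\propto\exp\bigl(-\frac{\delta F}{\delta m}(\pi,x)-|v|^2/2\bigr)$. It satisfies
an LSI, and hence $W_2^2(\nu,\pi)\le CH(\nu|\pi)$. Put $b_\infty=b(\pi,\cdot)$ and
$K_\infty=K_\pi$. Let $P_t$ be the Markov semigroup obtained by replacing the force
in \eqref{eq:mf} with $b_\infty$.

\begin{lem}[\cite{CLRW}]\label{lem:known}
There are constants depending only on $F$ such that, for every $\nu_0\in\cP_2$, the
flow $\nu_t$ of \eqref{eq:mf} satisfies
\[
W_2^2(\nu_t,\pi)+\mathbf1_{t\ge1}H(\nu_t|\pi)\le Ce^{-ct}W_2^2(\nu_0,\pi).
\]
The same holds for the linear flow $\nu_t=\nu_0P_t$.
\end{lem}

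This combines Theorem 2.1, Lemma 4.2 and Propositions 5.4 and 5.5 of \cite{CLRW},
with synchronous coupling for $t\le1$. The linear flow corresponds to the energy
$m\mapsto\langle m,\frac{\delta F}{\delta m}(\pi,\cdot)\rangle$. By
\eqref{eq:pinsker} and (A2), we get in particular
\begin{equation}\label{eq:relax}
\|m_t-\pi\|_w+\|b_t-b_\infty\|_\infty\le A_0e^{-c_0t}
\end{equation}
for some $A_0,c_0>0$, which we now fix.

\paragraph{Controlled processes.}
A \emph{force} is a continuous map $a_t(x)\in\R^n$, $x\in\R^n$, that is Lipschitz
in $x$ uniformly in $t$. An \emph{$a$-process with control $\alpha$} is a solution
of
\[
dX_t=V_t\,dt,\qquad dV_t=(-V_t+a_t(X_t)+\alpha_t)\,dt+\sqrt2\,dW_t,
\]
where $Z_0$ is square integrable, $\alpha$ is progressively measurable, and the
\emph{cost} $\cC_{s,t}=\frac14\E\int_s^t|\alpha_r|^2dr$ is finite. For $\alpha=0$
we denote the transition kernel by $P^a_{s,t}$ and the path law with initial law
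$\nu$ by $\PP^a_\nu$. We write $p_t(y,\cdot)=P^b_{0,t}(y,\cdot)$ for the force
$(b_t)$, so that $m_t=\int p_t(y,\cdot)\,m_0(dy)$.

If $Q$ is the law on $[s,t]$ of an $a$-process, with marginals $Q_r$, then
\begin{equation}\label{eq:girsanov}
H(Q|\PP^a_\nu)\le H(Q_s|\nu)+\cC_{s,t}.
\end{equation}
Conversely, every $Q$ with $H(Q|\PP^a_\nu)<\infty$ is the law of a controlled
process for which equality holds; see \cite{Leo}.

We also use the polynomial \emph{bridge} of \cite{GW}. Given $h=(h^x,h^v)$ and
$\tau\in(0,1]$, let $\gamma$ be the cubic with $(\gamma,\dot\gamma)=h$ at time $0$
and $(\gamma,\dot\gamma)=0$ at time $\tau$, extended by zero. Adding
$(\gamma,\dot\gamma)$ to an $a$-process moves its starting point by $h$ and leaves
it unchanged after time $\tau$. The control changes by
$\ddot\gamma+\dot\gamma+a(X)-a(X+\gamma)$, whose squared $L^2$ norm in time is at
most
\begin{equation}\label{eq:bridgecost}
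C\bigl(\tau^{-3}|h^x|^2+\tau^{-1}|h^v|^2\bigr).
\end{equation}
Choosing $h$ by an optimal coupling and using \eqref{eq:girsanov}, we obtain
\begin{equation}\label{eq:bridge}
H\bigl(Q_{s+\tau}\big|\nu P^a_{s,s+\tau}\bigr)
\le C\bigl(\tau^{-3}W_2^2(Q_s,\nu)+\cC_{s,s+\tau}\bigr).
\end{equation}
In both bounds $C$ depends only on the Lipschitz constant of $a$, and not on $n$.
Finally, for bounded Lipschitz $f$ we have Duhamel's formula
(Appendix~\ref{app:linear}):
\begin{equation}\label{eq:duhamel}
\E f(Z_t)-\E P^a_{s,t}f(Z_s)
=\int_s^t\E\bigl[\alpha_r\cdot\nabla_vP^a_{r,t}f(Z_r)\bigr]dr.
\end{equation}

\subsection{Forgetting the initial value}

Call a force on $\R^d$ \emph{admissible} if it is $M$-Lipschitz and
$\|a_r-b_\infty\|_\infty\le A_0e^{-c_0r}$. By \eqref{eq:relax}, this covers
$b_\infty$, every shift $r\mapsto b_{s+r}$, and the reversed force
$r\mapsto b_{t-r}$ on $[0,t/2]$.

\begin{lem}\label{lem:iss}
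If $a$ is admissible, every $a$-process satisfies
\[
W_2^2(Q_t,\pi)+\mathbf1_{t\ge1}H(Q_t|\pi)
\le Ce^{-ct}\langle Q_0,w^2\rangle+C\int_0^te^{-c(t-r)}\E|\alpha_r|^2dr.
\]
\end{lem}

\begin{proof}
Counting $a-b_\infty$ as part of the control, we may assume $a=b_\infty$. By
Lemma~\ref{lem:known}, choose $\tau$ with
$W_2^2(\nu P_\tau,\pi)\le\frac14W_2^2(\nu,\pi)$ for all $\nu$. Synchronous coupling
gives $W_2^2(Q_{s+r},Q_sP_r)\le C\cC_{s,s+r}$ for $r\le\tau$. Hence
\[
W_2^2(Q_{s+\tau},\pi)\le\tfrac12W_2^2(Q_s,\pi)+C\cC_{s,s+\tau},
\]
and iteration gives the Wasserstein bound. For the entropy, apply
\eqref{eq:bridge} on $[t-1,t]$ with $\nu=\pi$.
\end{proof}

In particular $\E_Q|Z_t|^2\le C\bigl(w(y)^2+H(Q|\PP^b_{\delta_y})\bigr)$ for every
path law $Q$. The Gibbs formula then yields
\begin{equation}\label{eq:subg}
\int e^{c|z|^2}p_t(y,dz)\le e^{Cw(y)^2},\qquad t\ge0.
\end{equation}
If $m_0$ is sub-Gaussian, then so is $m_t$, uniformly in $t$.

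\begin{lem}[R\'enyi convergence]\label{lem:renyi}
Let $a$ and $a'$ be admissible. Let $\nu$ be a Dirac mass or $\pi$, and let
$\nu'\in\cP_2$. Put $\nu_t=\nu P^a_{0,t}$ and $\nu'_t=\nu'P^{a'}_{0,t}$. Then, for
$q>1$ and $t\ge Cq$,
\[
\log\int\Bigl(\frac{d\nu_t}{d\nu'_t}\Bigr)^qd\nu'_t
\le Cq\,e^{-ct}\langle\nu+\nu',w^2\rangle.
\]
\end{lem}

\begin{proof}
Put $J=\langle\nu+\nu',w^2\rangle$ and let $t\ge4$. Take $\lambda$ with
$\mathcal H=H(\lambda|\nu_t)<\infty$, and set
$Q=\frac{d\lambda}{d\nu_t}(Z_t)\PP^a_\nu$. This is the law of an $a$-process with
$Q_t=\lambda$ and $H(Q_0|\nu)+\cC_{0,t}=\mathcal H$. For both choices of $\nu$ we
have $\langle Q_0,w^2\rangle\le C(J+\mathcal H)$.

Apply Lemma~\ref{lem:iss} to $Q_s$ and to $\nu'_s$, and average over
$s\in[t/2,t-1]$. This produces an $s$ in that interval with
\[
W_2^2(Q_s,\nu'_s)+\cC_{s,s+1}\le Ce^{-ct}J+C\mathcal H/t.
\]
Now view the process as an $a'$-process. Its control $\alpha+a-a'$ has square at
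most $(1+1/t)|\alpha_r|^2+Cte^{-2c_0r}$. Using \eqref{eq:bridge} on $[s,s+1]$ and
\eqref{eq:girsanov} on $[s+1,t]$, we get
\[
H(\lambda|\nu'_t)\le(1+C/t)H(\lambda|\nu_t)+Ce^{-ct}J.
\]
By the Gibbs formula, the quantity to be bounded equals
$\sup_\lambda\{(q-1)H(\lambda|\nu'_t)-qH(\lambda|\nu_t)\}$. It remains to note that
$(q-1)(1+C/t)\le q$ for $t\ge Cq$.
\end{proof}

\subsection{Hypercontractivity and decay of the score}

\begin{lem}[Hypercontractivity]\label{lem:hyper}
Let $m_0$ be sub-Gaussian. There is $T\ge1$ such that, for all $s\ge0$ and
$k\ge1$, every path law $Q$ on $[s,s+T]$ with values in $\R^{2dk}$ satisfies
\begin{equation}\label{eq:hyper}
\tfrac34H(Q_s|m_s^{\otimes k})+\tfrac12H(Q_{s+T}|m_{s+T}^{\otimes k})
\le H\bigl(Q\big|(\PP^b_{m_s})^{\otimes k}\bigr).
\end{equation}
Moreover, $m_t$ satisfies an LSI with a constant uniform in $t\ge T$. The constant
is uniform in $t\ge0$ if $m_0$ satisfies an LSI.
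\end{lem}

\begin{proof}
Put $t=s+T$ and $P=P^b_{s,t}$. Let $\chi(y)$ be the $L^2(m_t)$ norm of
$dP(y,\cdot)/dm_t-1$. Lemma~\ref{lem:renyi} gives
$1+\chi(y)^2\le\exp(Ce^{-cT}w(y)^2)$. Since $m_s$ is uniformly sub-Gaussian, we can
fix $T$ with $\|\chi\|_{L^4(m_s)}\le1/2$ for all $s$.

Let $f$ have mean $\bar f$ and variance $\sigma^2$ under $m_t$. Then $G=Pf-\bar f$
is centered under $m_s$ and $\|G\|_{L^4(m_s)}\le\sigma/2$. Therefore
\[
\int(Pf)^4dm_s\le\bar f^4+8\bar f^2\|G\|_4^2+3\|G\|_4^4\le(\bar f^2+\sigma^2)^2.
\]
So $P$ is a contraction from $L^2(m_t)$ to $L^4(m_s)$. By Minkowski's inequality,
so are its tensor powers. H\"older's inequality gives
\[
\E\,e^{\frac34f_1(Z_s)+\frac12f_2(Z_t)}\le
\langle m_s^{\otimes k},e^{f_1}\rangle^{3/4}
\langle m_t^{\otimes k},e^{f_2}\rangle^{1/2}
\]
under $(\PP^b_{m_s})^{\otimes k}$, and the Gibbs formula turns this into
\eqref{eq:hyper}.

The passage to an LSI is standard; compare \cite{MRW}. For a smooth probability
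density $f$ with respect to $m_t$, the choice $Q=f(Z_t)\PP^b_{m_s}$ in
\eqref{eq:hyper} gives $\Ent_{m_s}(Pf)\le\frac23\Ent_{m_t}f$. Each $P(y,\cdot)$ is
a Lipschitz image of Wiener measure, so it satisfies an LSI with a constant
depending only on $M$ and $T$. Thus
\[
\Ent_{m_t}f=\int\Ent_{P(y,\cdot)}f\,m_s(dy)+\Ent_{m_s}(Pf)
\le C\int\frac{|\nabla f|^2}f\,dm_t+\frac23\Ent_{m_t}f.
\]
Finally, for $t\le T$ the law $m_t$ is a Lipschitz image of the product of $m_0$
and Wiener measure. This proves the last claim.
\end{proof}

Set $U_t(x)=\frac{\delta F}{\delta m}(m_t,x)-\frac{\delta F}{\delta m}(m_t,0)$,
define $U_\infty$ likewise from $\pi$, and put $g_t=\partial_tU_t$. The chain rule
and the symmetry of the second derivative give, for $\eta$ of zero mass,
\begin{equation}\label{eq:g}
\langle\eta,g_t\rangle=-\int v\cdot K_t\eta(x)\,m_t(dx\,dv).
\end{equation}
Take $\eta=\delta_x-\delta_{x'}$ and apply the Gaussian transport inequality to the
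law of $V_t$ given $X_t$. For $t\ge1$ we find
\begin{equation}\label{eq:glip}
\operatorname{Lip}(g_t)\le M\,\E\bigl|\E[V_t|X_t]\bigr|
\le M\sqrt{2H(m_t|\pi)}\le Ce^{-ct}.
\end{equation}

\begin{lem}[Decay of the score]\label{lem:score}
There is $t_0\ge2$ such that, for $t\ge t_0$, the law $p_t(y,\cdot)$ has a positive
locally Lipschitz density, and $u_t(y,z):=\nabla_v\log p_t(y,z)+v$ satisfies
\[
|u_t(y,z)|\le Ce^{-ct}(1+|y|+|z|).
\]
\end{lem}

\begin{proof}
\proofstep{Time reversal}
Put $s=t/2$, $f=dp_s(y,\cdot)/d\pi$ and $\check z=(x,-v)$. Let $Y=(Y^x,Y^v)$ be the
uncontrolled process on $[0,s]$ with force $r\mapsto b_{t-r}$, started from $z$. We
claim that, up to a factor independent of $z$,
\begin{equation}\label{eq:reverse}
p_t(y,\check z)\,e^{U_t(x)+|v|^2/2}=\E_ze^\Phi,\qquad
\Phi=\log f(\check Y_s)+(U_s-U_\infty)(Y^x_s)+\int_0^sg_{t-r}(Y^x_r)\,dr.
\end{equation}
For a constant potential $U$, the adjoint of the kinetic semigroup in
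$L^2(e^{-U-|v|^2/2})$ is its conjugate by $z\mapsto\check z$. Apply this on each
step of a piecewise constant approximation of $(U_r)$. A jump from $U$ to $U'$
multiplies the relative density by $e^{U'-U}$. We pass to the limit against
compactly supported test functions at both ends. This is allowed because
$|g_r(x)|\le C|x|$ and $\sup_r|Y_r|$ has all exponential moments. A monotone class
argument then gives \eqref{eq:reverse}.

\proofstep{Exponential moments}
Consider a controlled version of $Y$ with total cost $\cC$. Lemma~\ref{lem:iss}
gives
\[
H(\Law(Y_s)|\pi)\le Ce^{-ct}w(z)^2+C_1\cC,\qquad
\sup_{r\le s}\E|Y_r|^2\le C(w(z)^2+\cC),
\]
for some $C_1\ge1$. Fix $q=4C_1$. Lemma~\ref{lem:renyi}, used in both directions,
shows that $\log\int f^{\pm q}d\pi\le Ce^{-ct}w(y)^2$ for $t\ge t_0$, if $t_0$ is
large. By the Gibbs formula, \eqref{eq:relax} and \eqref{eq:glip},
\begin{align*}
\E[\pm2\Phi]&\le\frac2q\Bigl(H(\Law(Y_s)|\pi)+\log\int f^{\pm q}d\pi\Bigr)
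+Ce^{-ct}\bigl(w(z)+\sqrt{\cC}\bigr)\\
&\le\cC+Ce^{-ct}\bigl(w(y)^2+w(z)^2\bigr).
\end{align*}
Taking the supremum over controls, we obtain
\begin{equation}\label{eq:Phi}
\log\E_ze^{\pm2\Phi}\le Ce^{-ct}\bigl(w(y)^2+w(z)^2\bigr).
\end{equation}

\proofstep{Gradient}
Let $\ell(z)=\log\E_ze^\Phi$. The path law $Q$ with density $e^{\Phi-\ell(z)}$ is
that of a controlled process. By Jensen's inequality, its cost satisfies
\[
D=\E_Q\Phi-\ell(z)\le\log\E_ze^{2\Phi}-2\ell(z)
\le\log\E_ze^{2\Phi}+\log\E_ze^{-2\Phi}.
\]
Add to this process the bridge from $h$ with $\tau=1$. The endpoint is unchanged,
so $\Phi$ changes by at most $Ce^{-ct}|h|$. By \eqref{eq:bridgecost}, the cost
increases by at most $C|h|(\sqrt D+|h|)$. The Gibbs formula gives
\[
\ell(z+h)\ge\ell(z)-C|h|\bigl(e^{-ct}+\sqrt D+|h|\bigr).
\]
With \eqref{eq:Phi}, this shows that $\ell$ is locally Lipschitz and
$|\nabla\ell|\le Ce^{-ct}(w(y)+w(z))$. Since $u_t(y,\check z)=-\nabla_v\ell(z)$,
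the lemma follows.
\end{proof}

\subsection{Linearized stability}

Let $P^\dagger_t$ be the adjoint of $P_t$ in $L^2(\pi)$. For $\eta$ of zero mass,
put $\mathcal A\eta=v\cdot K_\infty\eta(x)$. This function is centered under $\pi$,
and $\|\mathcal A\eta\|_{L^2(\pi)}\le C\|\eta\|_w$. For a flow $(\eta_s)$ of such
measures, locally bounded in $\|\cdot\|_w$, define
\[
(\mathcal T\eta)_t=\Bigl(\int_0^tP^\dagger_{t-s}\mathcal A\eta_s\,ds\Bigr)\pi.
\]
Gaussian integration by parts gives, for bounded Lipschitz $\varphi$,
\[
\langle(\mathcal T\eta)_t,\varphi\rangle
=\int_0^t\langle\pi,K_\infty\eta_s\cdot\nabla_vP_{t-s}\varphi\rangle\,ds.
\]

\begin{lem}\label{lem:linear}
If $\varphi$ is bounded and Lipschitz with $|\varphi|\le w$, then
\begin{equation}\label{eq:grad}
|\nabla_vP_t\varphi|\le Ct^{-1/2}e^{-ct}w.
\end{equation}
Moreover, with $\sigma=\eta-\mathcal T\eta$,
\begin{equation}\label{eq:resolvent}
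\|\eta_t\|_w\le\|\sigma_t\|_w+C\int_0^te^{-c(t-s)}\|\sigma_s\|_w\,ds.
\end{equation}
\end{lem}

\begin{proof}
Put $\tau=t\wedge1$. Lemma~\ref{lem:iss} and \eqref{eq:pinsker} give
$|P_{t-\tau}\varphi-\langle\pi,\varphi\rangle|\le Ce^{-ct}w$. For $h=(0,h^v)$,
\eqref{eq:bridgecost} gives $H(\delta_zP_\tau|\delta_{z+h}P_\tau)\le C|h|^2/\tau$.
A second use of \eqref{eq:pinsker} proves \eqref{eq:grad}.

The map $f\mapsto\mathcal A(f\pi)$ is bounded on the centered functions of
$L^2(\pi)$. Let $S_t$ be the corresponding perturbation of the semigroup
$P^\dagger_t$, so that $\zeta_t=(S_tf)\pi$ solves
$\zeta_t=(P^\dagger_tf)\pi+(\mathcal T\zeta)_t$. Variation of constants gives
\[
\eta_t=\sigma_t+\Bigl(\int_0^tS_{t-s}\mathcal A\sigma_s\,ds\Bigr)\pi.
\]
It therefore suffices to prove $\|(S_tf)\pi\|_w\le Ce^{-ct}\|f\|_{L^2(\pi)}$. By
density we may take $f$ bounded and centered.

Let $\nu_t$ be the non-linear flow started from $(1+\varepsilon f)\pi$, with
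$\varepsilon$ small. Then $H(\nu_0|\pi)\le\varepsilon^2\|f\|_2^2$. We use
Lemma~\ref{lem:known}, together with \eqref{eq:girsanov} for $t\le1$, and then
\eqref{eq:pinsker}. This gives
\begin{equation}\label{eq:smallflow}
\|\nu_t-\pi\|_w\le C\varepsilon e^{-ct}\|f\|_2.
\end{equation}
Apply \eqref{eq:duhamel} with $a=b_\infty$ and control $b(\nu_s,\cdot)-b_\infty$.
By \eqref{eq:taylor}, \eqref{eq:grad} and \eqref{eq:smallflow},
\[
\nu_t-\pi=\varepsilon(P^\dagger_tf)\pi+(\mathcal T(\nu-\pi))_t+O(\varepsilon^2)
\]
in the norm $\|\cdot\|_w$. For fixed $t$, Gr\"onwall's lemma shows that
$(\nu_t-\pi)/\varepsilon\to(S_tf)\pi$ in this norm. We conclude by letting
$\varepsilon\to0$ in \eqref{eq:smallflow}.
\end{proof}

\section{Global propagation of chaos}\label{sec:global}

\subsection{Labels and quadratic fluctuations}

Let $(\mathbf Y,\mathbf Z_0)$ be an optimal coupling of $m_0^{\otimes N}$ and
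$m^N_0$, independent of the Brownian motions. We attach the fixed \emph{label}
$Y^i$ to particle $i$. The labelled state $e^i_t=(Y^i,Z^i_t)$ lies in
$E=\R^{2d}\times\R^{2d}$. Put
\[
\bar m^N_t=\Law(\mathbf e_t),\qquad\bar m_t(dy\,dz)=m_0(dy)p_t(y,dz),\qquad
\omega(y,z)=1+|y|+|z|.
\]
From now on $\mu$ denotes the empirical measure of $\mathbf e\in E^N$, and
$\xi^i_t=b(\mu,x^i)-b_t(x^i)$. The particle system is thus a process with force
$(b_t(x^i))_i$ and control $\boldsymbol\xi_t=(\xi^i_t)_i$.

Appendix~\ref{app:conc} constructs a function $\Xi\ge0$ of the labels alone, which
accounts for their heavy tails. It satisfies $\E\Xi\le C$, and $\Xi=0$ when $m_0$
is sub-Gaussian. We call a function $\Phi$ on $E^N$ \emph{tame at time $t$} if
\[
\|(|\Phi|-C\Xi)_+\|_{\psi_1}\le C\qquad\text{under }\bar m_t^{\otimes N}.
\]
Sums and averages of tame functions are tame. The appendix also proves the next
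lemma.

\begin{lem}[Quadratic fluctuations]\label{lem:tame}
Let $\chi:E\to\R^d$ and $G:E^2\to\R$ be measurable, with
$|G(e,e')|\le\omega(e)\omega(e')$. With constants independent of $t$, $N$, $\chi$
and $G$:
\begin{itemize}
\item[(i)] $\|N\,r_t(\mu,\chi(e^1))\|_{\psi_1}\le C$ under $\bar m_t^{\otimes N}$;
\item[(ii)] $N\int\omega\,|r_t(\mu,\chi)|\,d(\mu+\bar m_t)$ is tame at time $t$;
\item[(iii)] $N\iint G\,d(\mu-\bar m_t)^{\otimes2}$ is tame at time $t$.
\end{itemize}
\end{lem}

Put $\Sigma_k=\sum_{j\le k}K_t(\delta_{z^j}-m_t)(x^1)$. Under $m_t^{\otimes N}$ and
given $z^1$, the terms with $j\ge2$ are independent and centered. Every term is
bounded by $Cw(z^j)$. Hence, under $m_t^{\otimes N}$,
\begin{equation}\label{eq:Sigma}
\|\Sigma_k\|_2\le C\sqrt k,\qquad\text{and}\qquad
\|\Sigma_k\|_{\psi_2}\le C\sqrt k\quad\text{if $m_0$ is sub-Gaussian.}
\end{equation}
Now $\xi^1_t=\Sigma_N/N+r_t(\mu,x^1)$ and $|r_t|\le4M$. So $|\boldsymbol\xi_t|^2$
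has mean at most $C$ under $m_t^{\otimes N}$, and it is tame when $m_0$ is
sub-Gaussian.

\subsection{The modulated energy along trajectories}

Whenever $h_t=d\bar m^N_t/d\bar m_t^{\otimes N}$ exists, put
\[
\ell_q(t)=\|(\log h_t)_+(\mathbf e_t)\|_q,\qquad q\ge1.
\]
Note that $H(\bar m^N_t|\bar m_t^{\otimes N})\le\ell_1(t)\le
H(\bar m^N_t|\bar m_t^{\otimes N})+1$. We need two elementary facts.

First, if $\langle\bar m_t^{\otimes N},e^\Phi\rangle\le2$, then
$\E\,e^{(\Phi-\log h_t)(\mathbf e_t)}\le2$. Consequently
\begin{equation}\label{eq:change}
\|\Phi(\mathbf e_t)\|_q\le C\bigl(q+\|\Xi\|_q+\ell_q(t)\bigr)
\qquad\text{for every $\Phi$ tame at time $t$.}
\end{equation}
Second, suppose that a finite random variable $\Lambda$ satisfies
\begin{equation}\label{eq:dom}
\E\bigl[f(\mathbf e_t)e^{-\Lambda}\bigr]\le\langle\bar m_t^{\otimes N},f\rangle
\qquad\text{for all }f\ge0.
\end{equation}
Then $h_t$ exists and $h_t\,\E[e^{-\Lambda}|\mathbf e_t]\le1$. By Jensen's
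inequality, $\ell_q(t)\le\|\Lambda_+\|_q$.

\begin{prop}\label{prop:long}
Let $q\ge1$. Suppose that $\ell_q(t_0)<\infty$ and that $\E|\mathbf e_s|^{2q}$ is
locally bounded in $s$. Then, with $C$ independent of $q$,
\[
\sup_{t\ge t_0}\ell_q(t)\le C\bigl(q+\|\Xi\|_q+\ell_q(t_0)\bigr).
\]
\end{prop}

\begin{proof}
\proofstep{Feynman--Kac inequality}
Fix the labels $\mathbf y$ and let $\rho_s=\bigotimes_ip_s(y^i,\cdot)$. Let $P^N$ be
the semigroup of \eqref{eq:ps}. Independent particles with force $b_s$ form a
process with the force of \eqref{eq:ps} and the control $-\boldsymbol\xi_s$.

Apply \eqref{eq:duhamel} and integrate by parts in $\mathbf v$. This is allowed by
Lemma~\ref{lem:score}, and $\boldsymbol\xi_s$ does not depend on $\mathbf v$. For
$t\ge t_0$ we get
\[
\rho_t=\rho_{t_0}P^N_{t-t_0}+\int_{t_0}^t(J_s\rho_s)P^N_{t-s}\,ds,\qquad
J_s=\sum_i\xi^i_s\cdot\bigl(u_s(e^i)-v^i\bigr).
\]
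Apply Lemma~\ref{lem:fk} and integrate over the labels. Since the measure
$h_{t_0}^{-1}\bar m^N_{t_0}$ is at most $\bar m_{t_0}^{\otimes N}$, we obtain
\begin{equation}\label{eq:fkN}
\E\Bigl[\frac{f(\mathbf e_t)}{h_{t_0}(\mathbf e_{t_0})}
\exp\int_{t_0}^tJ_s(\mathbf e_s)\,ds\Bigr]
\le\langle\bar m_t^{\otimes N},f\rangle,\qquad f\ge0.
\end{equation}

\proofstep{Removing a total derivative}
The modulated energy
\[
B_s=N\bigl(F(\mu)-F(m_s)-\langle\mu-m_s,U_s\rangle\bigr)
\]
is nonnegative by (A1). It depends only on the positions, which are $C^1$ in time.
Along trajectories, \eqref{eq:g} gives
\[
\frac d{ds}B_s=-\sum_iV^i_s\cdot\xi^i_s-N\langle\mu-m_s,g_s\rangle
=-\sum_iV^i_s\cdot\xi^i_s+N\int v\cdot K_s(\mu-m_s)(x)\,dm_s.
\]
Because $\int\nabla_vp_s\,dv=0$, the last integral equals
$\int u_s\cdot K_s(\mu-m_s)\,d\bar m_s$. Hence $J_s=\frac d{ds}B_s+\Psi_s$, where
\[
\Psi_s=N\iint u_s(e)\cdot K_s(x,x')\,(\mu-\bar m_s)(de)\,(\mu-\bar m_s)(de')
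+\sum_iu_s(e^i)\cdot r_s(\mu,x^i).
\]
As $B_t\ge0$, \eqref{eq:fkN} implies \eqref{eq:dom} with
\begin{equation}\label{eq:Lambda}
\Lambda=\log h_{t_0}(\mathbf e_{t_0})+B_{t_0}(\mathbf e_{t_0})
+\int_{t_0}^t|\Psi_s(\mathbf e_s)|\,ds.
\end{equation}

\proofstep{Conclusion}
Lemmas~\ref{lem:score} and~\ref{lem:tame} show that $e^{cs}\Psi_s$ is tame at time
$s$. By convexity,
\begin{align*}
0\le B_s&\le N\Bigl\langle\mu-m_s,\frac{\delta F}{\delta m}(\mu,\cdot)
-\frac{\delta F}{\delta m}(m_s,\cdot)\Bigr\rangle\\
&=-N\int_0^1\!\!\int x\cdot\bigl(K_s(\mu-m_s)(\theta x)+r_s(\mu,\theta x)\bigr)
(\mu-m_s)(dx)\,d\theta.
\end{align*}
So $B_s$ is tame too. With $A=q+\|\Xi\|_q+\ell_q(t_0)$, \eqref{eq:change} and
\eqref{eq:Lambda} give
\[
\ell_q(t)\le CA+C\int_{t_0}^te^{-cs}\bigl(A+\ell_q(s)\bigr)ds.
\]
The crude bound $|\Psi_s|\le C(N+|\mathbf e_s|^2)$ in \eqref{eq:Lambda} shows that
$\ell_q$ is locally bounded. Gr\"onwall's lemma finishes the proof.
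\end{proof}

\subsection{Proof of Theorem~\ref{thm:global}}

Put $D_0=W_2^2(m^N_0,m_0^{\otimes N})$. Let $\tilde Z^i$ be the uncontrolled
$b$-process started from $Y^i$ and driven by $W^i$. These processes are independent
with law $m_t$. Let $\tilde{\boldsymbol\xi}_t$ be the function $\boldsymbol\xi_t$
evaluated at $\tilde{\mathbf Z}_t$, so that $\E|\tilde{\boldsymbol\xi}_t|^2\le C$.
By (A2),
\[
|\boldsymbol\xi_t-\tilde{\boldsymbol\xi}_t|\le C|\mathbf Z_t-\tilde{\mathbf Z}_t|.
\]
Gr\"onwall's lemma therefore gives
\begin{equation}\label{eq:finite}
\E|\mathbf Z_t-\tilde{\mathbf Z}_t|^2+\E|\boldsymbol\xi_t|^2\le Ce^{Ct}(1+D_0).
\end{equation}
Given $\mathbf Y$, apply \eqref{eq:bridge} on $[0,t\wedge1]$ with
$\nu=\delta_{\mathbf Y}$, and \eqref{eq:girsanov} afterwards. Averaging over the
labels, we get
\[
H(\bar m^N_t|\bar m_t^{\otimes N})\le C\bigl(1+(t\wedge1)^{-3}D_0\bigr),
\qquad0<t\le t_0.
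\]
Proposition~\ref{prop:long} with $q=1$ extends this bound to $t\ge t_0$. Forgetting
the labels decreases the entropy, which proves the first claim. The second follows
from \eqref{eq:chain}.\qed

\section{Local propagation of chaos}\label{sec:local}

In this section $m_0$ is sub-Gaussian, so that $\Xi=0$. Until the last step we also
assume $m^N_0=m_0^{\otimes N}$.

\subsection{From the R\'enyi bound to conditional laws}

\begin{prop}[Global R\'enyi bound]\label{prop:renyiN}
There is $\delta>0$ such that, for all $N$ and $t\ge0$,
\[
\int\Bigl(\frac{dm^N_t}{dm_t^{\otimes N}}\Bigr)^{1+\delta}dm_t^{\otimes N}\le C.
\]
\end{prop}

\begin{proof}
All moments of $\mathbf e_s$ are locally bounded in time. By Girsanov's theorem,
which applies because the drifts have linear growth, \eqref{eq:dom} holds with
\[
\Lambda=\frac1{\sqrt2}\int_0^t\boldsymbol\xi_s\cdot d\mathbf W_s
+\frac14\int_0^t|\boldsymbol\xi_s|^2ds.
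\]
For $q\ge2$, the Burkholder--Davis--Gundy inequality holds with constant
$C\sqrt q$. Since $|\boldsymbol\xi_s|^2$ is tame, \eqref{eq:change} gives
\[
\ell_q(t)\le Cq+C\int_0^t\bigl\||\boldsymbol\xi_s|^2\bigr\|_q\,ds
\le Cq+C\int_0^t\bigl(q+\ell_q(s)\bigr)ds.
\]
Thus $\ell_q(t)\le Cq$ on $[0,t_0]$, and then for all $t$ by
Proposition~\ref{prop:long}. This means $\E\,h_t(\mathbf e_t)^\delta\le2$ for some
$\delta>0$. Jensen's inequality removes the labels.
\end{proof}

By H\"older's inequality, every $\psi_1$ or $\psi_2$ bound under $m_t^{\otimes N}$
now holds under $m^N_t$, up to a constant factor.

\begin{lem}[Conditional laws]\label{lem:static}
Let $\nu^k_t=\Law(Z^N_t|Z^1_t,\dots,Z^k_t)$. For $1\le k\le N/2$,
\[
\E\|\nu^k_t-m^{N,1}_t\|_w^2\le Ck/N^2.
\]
\end{lem}

\begin{proof}
Put $n=\lceil N/2\rceil$. Let $\mathbf B$ consist of the last $n$ particles at time
$t$, and let $\mathbf A$ consist of the first $k$. Write
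$H_j=H(m^{N,j}_t|m_t^{\otimes j})$. By the convexity in \eqref{eq:chain} and
Theorem~\ref{thm:global}, the mutual information satisfies
\begin{equation}\label{eq:info}
\E H\bigl(\Law(\mathbf B|\mathbf A)\big|\Law(\mathbf B)\bigr)
=H_{n+k}-H_n-H_k\le\frac k{N-n}H_N\le C\frac kN.
\end{equation}
For $|\varphi|\le w$, put
\[
S_\varphi=n^{-1/2}\sum_{j>N-n}\bigl(\varphi(z^j)-\langle m_t,\varphi\rangle\bigr).
\]
Its $\psi_2$ norm is at most $C$ under $m_t^{\otimes N}$, and hence under $m^N_t$.
After centering, we get
$\log\E\,e^{\lambda(S_\varphi-\E S_\varphi)}\le C\lambda^2$ for all real $\lambda$.
The Gibbs formula, optimized in $\lambda$ as in \cite{BG}, gives
\[
|\langle Q,S_\varphi\rangle-\E S_\varphi|^2\le CH(Q|\Law(\mathbf B))
\]
for every probability $Q$ and every such $\varphi$.

Take $Q=\Law(\mathbf B|\mathbf A)$. By exchangeability, the left side is
$n\langle\nu^k_t-m^{N,1}_t,\varphi\rangle^2$. We take the supremum over $\varphi$,
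then the expectation, and use \eqref{eq:info}.
\end{proof}

Let $\eta_t=m^{N,1}_t-m_t$. Theorem~\ref{thm:global} and \eqref{eq:pinsker} give
$\|\eta_t\|_w^2\le C/N$. Split the empirical measure into the first $k$ particles
and the others. For $k\le N/2$ we obtain
\begin{equation}\label{eq:drift}
\E\bigl[\xi^1_t\big|Z^1_t,\dots,Z^k_t\bigr]=K_t\eta_t(X^1_t)+\varepsilon^k_t,
\qquad\|\varepsilon^k_t\|_2\le C\sqrt k/N.
\end{equation}
Indeed,
\[
\varepsilon^k_t=\frac{\Sigma_k}N
+\frac{N-k}NK_t(\nu^k_t-m^{N,1}_t)(X^1_t)-\frac kNK_t\eta_t(X^1_t)
+\E\bigl[r_t(\mu,X^1_t)\big|Z^1_t,\dots,Z^k_t\bigr].
\]
The four terms are bounded, in order, by \eqref{eq:Sigma}, Lemma~\ref{lem:static},
the inequality $kN^{-3/2}\le\sqrt k/N$, and Lemma~\ref{lem:tame}(i).

\subsection{The one-particle marginal}

\begin{lem}\label{lem:bias}
We have $\sup_{t\ge0}\|\eta_t\|_w\le C/N$.
\end{lem}

\begin{proof}
Let $\varphi$ be bounded and Lipschitz with $|\varphi|\le w$, and put
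$\phi_s=\nabla_vP_{t-s}\varphi$. Apply \eqref{eq:duhamel} with $a=b_\infty$ to
particle $1$ and to the mean field process, and subtract. Using \eqref{eq:drift}
with $k=1$, we find
\begin{multline*}
\langle\eta_t-(\mathcal T\eta)_t,\varphi\rangle=\int_0^t\Bigl(
\langle\eta_s,(b_s-b_\infty)\cdot\phi_s\rangle
+\langle m_s-\pi+\eta_s,K_s\eta_s\cdot\phi_s\rangle\\
+\langle\pi,(K_s-K_\infty)\eta_s\cdot\phi_s\rangle
+\E[\varepsilon^1_s\cdot\phi_s(Z^1_s)]\Bigr)ds.
\end{multline*}
By \eqref{eq:taylor}, \eqref{eq:relax} and \eqref{eq:grad}, the integrand is at most
\[
C(t-s)^{-1/2}e^{-c(t-s)}\bigl(e^{-cs}\|\eta_s\|_w+\|\eta_s\|_w^2+N^{-1}\bigr),
\]
and we already know that $\|\eta_s\|_w^2\le C/N$. Take the supremum over $\varphi$
and apply \eqref{eq:resolvent}. With a smaller $c$, this gives
\[
\|\eta_t\|_w\le\frac CN+Ce^{-ct}\int_0^t(t-s)^{-1/2}\|\eta_s\|_w\,ds.
\]
Choose $t_1$ such that $2C\sqrt t\,e^{-ct}\le1/2$ for $t\ge t_1$. On $[0,t_1]$, the
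singular Gr\"onwall lemma gives the claim. For $t\ge t_1$, the last term is at most
half of the finite quantity $\sup_s\|\eta_s\|_w$, so it can be absorbed.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\proofstep{Entropy}
Write $H_k(t)=H(m^{N,k}_t|m_t^{\otimes k})$. For $k>N/2$, Theorem~\ref{thm:global}
suffices. For $k\le N/2$, \eqref{eq:drift}, Lemma~\ref{lem:bias} and
exchangeability give
\[
\sum_{i\le k}\E\bigl|\E[\xi^i_t|Z^1_t,\dots,Z^k_t]\bigr|^2\le Ck^2/N^2,\qquad t\ge0.
\]
We use the mimicking theorem \cite[Corollary 3.7]{BS}. For an It\^o process with
integrable drift and constant diffusion matrix, it provides a weak solution with
the same one-time marginals, whose drift is the conditional expectation of the
original drift given the current state.

Applied to the first $k$ particles, it yields a process with force
$(b_t(x^i))_{i\le k}$, marginals $m^{N,k}_t$, and cost
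$\cC_{s,t}\le C(t-s)k^2/N^2$. By \eqref{eq:girsanov},
\[
H_k(t)\le H_k(s)+C(t-s)k^2/N^2,\qquad s\le t.
\]
Combining \eqref{eq:girsanov} with \eqref{eq:hyper} gives
\[
H_k(s+T)\le\tfrac12H_k(s)+CTk^2/N^2.
\]
Since $H_k(0)=0$, these two inequalities imply $\sup_tH_k(t)\le Ck^2/N^2$.

\proofstep{Wasserstein distance}
An LSI tensorizes and implies Talagrand's inequality \cite{OV}. So
Lemma~\ref{lem:hyper} gives $W_2^2(\nu,m_t^{\otimes k})\le CH(\nu|m_t^{\otimes k})$
for $t\ge T$, and for all $t$ if $m_0$ satisfies an LSI. This completes (i). For
general $m^N_0$, the same inequality and Theorem~\ref{thm:global} prove (ii) for
$t\ge T$, while \eqref{eq:finite} covers $t\le T$.\qed

\appendix

\section{Concentration of functionals of empirical measures}\label{app:conc}

\subsection{The Taylor remainder}

The next lemma is a non-linear version of \cite[Theorem 4]{JW}. Its proof uses the
second differences of the entropy, which also appear in \cite{RW}.

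\begin{lem}\label{lem:remainder}
Let $m\in\cP_2(\R^d)$ and $x\in\R^d$, and let $r$ be a coordinate of
$r_m(\cdot,x)$. For the empirical measure $\mu$ of $N$ independent samples from $m$,
\[
\E\exp\bigl(\pm Nr(\mu)/(10M)\bigr)\le e.
\]
\end{lem}

\begin{proof}
Let $Q$ be an exchangeable law with bounded density with respect to
$m^{\otimes N}$. We work under $Q$, with the notation of \eqref{eq:chain}. The
martingale $\rho_k=\E[\mu|Z^1,\dots,Z^k]$ goes from $\nu^0$ to $\mu$, and
\[
\rho_k-\rho_{k-1}=\frac1N(\delta_{Z^k}-\nu^{k-1})+\frac{N-k}N(\nu^k-\nu^{k-1}),
\]
where the last term is absent for $k=N$. Pinsker's inequality, \eqref{eq:chain} and
summation by parts give
\[
\sum_{k=1}^N\E\|\rho_k-\rho_{k-1}\|^2
\le\frac8N+4\sum_{k=1}^{N-1}\frac{(N-k)^2}{N^2}(d_k-d_{k-1})\le\frac{8+8H_N}N.
\]
Expand $r(\rho_k)$ around $\rho_{k-1}$ by \eqref{eq:taylor}. The first-order terms
have zero expectation. Moreover
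$|r(\rho_0)|\le M\|\nu^0-m\|^2\le2MH_N/N$. Hence
\[
N|\E_Qr(\mu)|\le M(8+10H_N).
\]
Since $r$ is bounded, we may take $Q\propto e^{\pm Nr(\mu)/(10M)}m^{\otimes N}$.
This measure attains the supremum in the Gibbs formula, and the claim follows.
\end{proof}

\subsection{Heavy tails}

For $a\in\R_+^N$ and $L>0$, define
\[
\kappa_L(a)=\frac1N\min\bigl\{|a'|_1^2:\ a',a''\in\R_+^N,\ a\le a'+a'',\
|a''|_2^2\le L^2N\bigr\}.
\]
This function is nondecreasing in $a$ and satisfies
$\kappa_{L+L'}(a+\tilde a)\le2\kappa_L(a)+2\kappa_{L'}(\tilde a)$. Taking $a'$
proportional to $a$ shows that $\kappa_L(a)\le(|a|_2^2-L^2N)_+$.

\begin{lem}\label{lem:outliers}
Let $R_1,\dots,R_N$ be i.i.d.\ copies of a square-integrable $R\ge0$, and put
$L^2=2\E R^2+1$. Then $\E\kappa_L(R_1,\dots,R_N)$ is bounded uniformly in $N$.
\end{lem}

\begin{proof}
Put $\tau_l=2^{-l}\sqrt N$. Let $l_*$ be the first $l\ge0$ with
$\sum_i(R_i\wedge\tau_l)^2\le L^2N$. Since $e^u\le1+2u$ on $[0,1]$, Markov's
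inequality gives
\[
\PP(l_*>l)\le e^{-L^24^l}\bigl(1+2\E R^2/\tau_l^2\bigr)^N\le e^{-4^l}.
\]
Take $a'_i=(R_i-\tau_{l_*})_+$. At most $L^24^{l_*}$ of these are nonzero, so
\[
|a'|_1\le\sum_i(R_i-\sqrt N)_++L^24^{l_*}\sqrt N.
\]
Because $(R-\sqrt N)_+\le R^2/\sqrt N$, the sum has second moment at most
$N\E R^2+N(\E R^2)^2$. Also $\E16^{l_*}\le C$.
\end{proof}

We can now define $\Xi$. By \eqref{eq:subg}, there is $A$ such that
$\zeta(y,z)=1+(|z|-A|y|)_+$ is sub-Gaussian under $\bar m_t$, uniformly in $t$.
With $R(y)=(1+A)|y|$ we have $\omega\le R+\zeta$. Set
\[
\Xi=\kappa_L\bigl(R(y^1),\dots,R(y^N)\bigr),
\]
with $L$ as in Lemma~\ref{lem:outliers}. If $m_0$ is sub-Gaussian, take instead
$R=0$ and $\zeta=\omega$, so that $\Xi=0$.

For $L'$ large, $\exp\bigl(c\sum_i(\zeta(e^i)^2-L'^2)\bigr)$ has mean at most one
under $\bar m_t^{\otimes N}$. So $\kappa_{L'}((\zeta(e^i))_i)$ has bounded $\psi_1$
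norm. It follows that, with $L_1=L+L'$,
\begin{equation}\label{eq:kappa}
\kappa(\mathbf e):=\kappa_{L_1}\bigl((\omega(e^i))_i\bigr)
\quad\text{is tame and has mean at most $C$.}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
All expectations and norms are taken under $\bar m_t^{\otimes N}$.

\proofstep{Part (i)}
By \eqref{eq:taylor}, changing one point of $\mu$ changes $r_t(\mu,x)$ by at most
$C/N$, uniformly in $x$. Replace $e^1$ in $\mu$ by an independent copy and apply
Lemma~\ref{lem:remainder} conditionally on $e^1$.

\proofstep{Part (ii)}
The integral against $\bar m_t$ has bounded $\psi_1$ norm, by
Lemma~\ref{lem:remainder} and Minkowski's inequality. For the integral against
$\mu$, put $s_i=|r_t(\mu,\chi(e^i))|$ and $s_*=\max_is_i$. The optimal splitting in
$\kappa$ gives
\[
\sum_i\omega(e^i)s_i\le L_1\Bigl(\frac1N\sum_i(Ns_i)^2\Bigr)^{1/2}
+\sqrt{N\kappa}\,s_*.
\]
By (i), the first term has $L^q$ norm at most $Cq$ for $q\ge2$. The second is at
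most $\kappa+Ns_*^2$.

A union bound in (i) gives $Ns_*\le Y+C\log N$, with $Y\ge0$ and
$\|Y\|_{\psi_1}\le C$. Since $s_*\le4M$,
\[
Ns_*^2\le4MY+\frac{C\log N}N(Y+C\log N)\le C(Y+1).
\]
We conclude by \eqref{eq:kappa}.

\proofstep{Part (iii)}
Let $\tilde{\mathbf e}$ be an independent copy of $\mathbf e$. Put
$a_i=\omega(e^i)+\omega(\tilde e^i)$ and
\[
\Delta_{ij}=G(e^i,e^j)-G(\tilde e^i,e^j)-G(e^i,\tilde e^j)
+G(\tilde e^i,\tilde e^j),\qquad D=\frac1N\sum_{i,j}\Delta_{ij}.
\]
The function in (iii) differs from $\E[D|\mathbf e]$ by at most
$2\langle\bar m_t,\omega^2\rangle$; the difference comes from the diagonal terms.

Let $\epsilon_i$ be independent uniform signs, and exchange $e^i$ with
$\tilde e^i$ whenever $\epsilon_i=-1$. This preserves the joint law and the vector
$a$. It turns $D$ into $N^{-1}\sum_{i,j}\epsilon_i\epsilon_j\Delta_{ij}$.

Now condition on $\mathbf e$ and $\tilde{\mathbf e}$, and take the optimal splitting
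in $\bar\kappa=\kappa_{2L_1}(a)$. Since $|\Delta_{ij}|\le a_ia_j$, we can write
\[
\Delta_{ij}=\theta_{ij}(a'_i+a''_i)(a'_j+a''_j),\qquad|\theta_{ij}|\le1.
\]
There are three kinds of terms.
\begin{itemize}
\item The $a'a'$ part is at most $\bar\kappa$.
\item The $a''a''$ part is a polynomial of degree two in the signs, with $L^2$ norm
at most $CL_1^2$. By Bonami's inequality its $L^q$ norm is at most $Cq$.
\item Each mixed part is at most $N^{-1/2}\sum_ia'_i|S_i|$, where
$S_i=N^{-1/2}\sum_j\theta_{ij}a''_j\epsilon_j$, or the same sum with $\theta_{ji}$.
These have $\|S_i\|_{\psi_2}\le C$. The part is therefore at most
$\sqrt{\bar\kappa}\,\bar S\le\bar\kappa+\bar S^2$, where $\bar S$ is a convex
combination of the $|S_i|$ and $\|\bar S^2\|_{\psi_1}\le C$.
\end{itemize}
Thus $\|(|D|-3\bar\kappa)_+\|_{\psi_1}\le C$. Finally
$\bar\kappa\le2\kappa(\mathbf e)+2\kappa(\tilde{\mathbf e})$. We take the conditional
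expectation given $\mathbf e$ and use Jensen's inequality and \eqref{eq:kappa}.
\end{proof}

\section{Duhamel and Feynman--Kac formulas}\label{app:linear}

\begin{proof}[Proof of \eqref{eq:duhamel}]
For smooth $a$ and $f$ with bounded derivatives, this is It\^o's formula. In
general, mollify both in space. The forces converge uniformly. The corresponding
functions $P^a_{r,t}f$ converge locally uniformly and have uniformly bounded
gradients, so the gradients converge weakly-$*$ in $L^\infty$.

By Girsanov's theorem, $Z_r$ has a density for $r>s$, because the force-free process
has Gaussian transition densities. Hence $\E[\alpha_r;Z_r\in dz]$ has an integrable
density for almost every $r$, and we can pass to the limit.
\end{proof}

\begin{lem}\label{lem:fk}
Let $(Z_r)$ be a Markov process with semigroup $\mathsf P$. Let $J_r(z)$ be
measurable and integrable in time along its paths. Suppose that probabilities
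$(\rho_r)_{s\le r\le t}$ satisfy $\int_s^t\langle\rho_r,|J_r|\rangle\,dr<\infty$ and
\[
\rho_{r'}=\rho_s\mathsf P_{r'-s}+\int_s^{r'}(J_r\rho_r)\mathsf P_{r'-r}\,dr,
\qquad s\le r'\le t.
\]
Then, for $Z_s\sim\rho_s$ and $f\ge0$,
\[
\E\Bigl[f(Z_t)\exp\int_s^tJ_r(Z_r)\,dr\Bigr]\le\langle\rho_t,f\rangle.
\]
\end{lem}

\begin{proof}
We may take $f$ bounded. For bounded $J'$, put
\[
f_r(z)=\E\Bigl[f(Z_t)\exp\int_r^tJ'_{r'}(Z_{r'})\,dr'\Bigm|Z_r=z\Bigr].
\]
The Markov property gives
$f_r=\mathsf P_{t-r}f+\int_r^t\mathsf P_{r'-r}(J'_{r'}f_{r'})\,dr'$. Insert this
into $\langle\rho_s,f_s\rangle+\int_s^t\langle\rho_r,J_rf_r\rangle\,dr$, and use
Fubini's theorem and the equation for $\rho$. The result is
\[
\langle\rho_t,f\rangle=\langle\rho_s,f_s\rangle
+\int_s^t\langle\rho_r,(J_r-J'_r)f_r\rangle\,dr.
\]
Choose $J'=(J\wedge n)\vee(-l)$. Then $J-J'\ge-(J+l)_-$ and
$0\le f_r\le e^{n(t-s)}\|f\|_\infty$. Letting $l\to\infty$ by dominated convergence
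proves the claim with $J\wedge n$ in place of $J$. Then let $n\to\infty$ by
monotone convergence.
\end{proof}

\end{document}
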